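\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}

\begin{document}
\title[Solutions of Morse index one]{Rotational symmetry of solutions of Morse index one to local and nonlocal equations in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 35B06; Secondary: 35R03, 35R11, 32V20, 49Q10.}
\keywords{Heisenberg group, ground state, fractional sub-Laplacian, Faber--Krahn problem, umbilicity}

\begin{abstract}
We consider the equation $(-\Delta_b)^{\gamma}u=f(u)$ in the Heisenberg group $H_n$, with $n\geq 3$, $0<\gamma\leq 1$ and $f'(0)<0$. We prove that a bounded solution of finite energy and Morse index at most one is rotationally invariant up to a Heisenberg translation. No partial symmetry is assumed. It follows that all subcritical ground states have this symmetry, and that the Faber--Krahn problem and the fractional isoperimetric problem are solved by rotationally invariant sets.
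\end{abstract}

\maketitle

\section{\textbf{Introduction and statement of the results}}

In \cite{CCHY1,CCHY2}, Cheng, Chiu, Hwang and Yang found a way to obtain rotational symmetry in the Heisenberg group $H_n$ without reflections. They work with the complex tangent bundle $\xi'$ of a hypersurface. On an umbilic hypersurface which is not a vertical cylinder over a plane curve, the Lie brackets of $\xi'$ generate spheres, and the centers of these spheres lie on one vertical line. In this paper we seek the same symmetry for the level sets of solutions of semilinear equations. Our aim is the Heisenberg counterpart, for ground states, of the symmetry theorem of Gidas, Ni and Nirenberg \cite{GNN}.

We begin with the notation. Let $\langle\cdot,\cdot\rangle$ be the real inner product of $\mathbb C^n$. The group $H_n=\mathbb C^n\times\mathbb R$ has the product
\[
(z,t)(z',t')=(z+z',\,t+t'-\langle iz,z'\rangle)
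\]
and the left invariant horizontal fields $\nabla_v=\partial_v-\langle iz,v\rangle\partial_t$, $v\in\mathbb C^n$. They define the horizontal gradient $\nabla$ and the sub-Laplacian $\Delta_b$. Put $\cL=-\Delta_b$. For $0<\gamma\leq1$ let $S^\gamma\subset L^2$ be the domain of the form
\[
\cE(v)=\|\cL^{\gamma/2}v\|_2^2 .
\]
Thus $\cE(v)=\int|\nabla v|^2$ if $\gamma=1$. A function is \emph{rotationally invariant} if it depends only on $|z|$ and $t$. Heisenberg translations are left translations. We study the equation
\begin{equation}\label{eq}
\cL^\gamma u=f(u),\qquad u\in S^\gamma\cap L^\infty .
\end{equation}
A solution has \emph{Morse index at most one} if there is no two-dimensional subspace of $S^\gamma$ on which the form
\[
\cQ(v)=\cE(v)-\int f'(u)v^2
\]
is negative definite. Our main result is the following.

\bigskip

\textbf{Theorem A}. \textit{Let $n\geq3$ and $0<\gamma\leq1$. Suppose $f\in C^1(\mathbb R)$, $f(0)=0$ and $f'(0)<0$. Then every solution of \eqref{eq} with Morse index at most one is rotationally invariant up to a Heisenberg translation.}

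\bigskip

In particular, if such a solution is smooth, its regular level sets are umbilic, by Theorem 2.6 in \cite{CCHY2}. Theorem A applies to minimizers under one constraint.

\bigskip

\textbf{Theorem B}. \textit{Let $n\geq3$, $0<\gamma\leq1$ and $1<q<\frac{n+1+\gamma}{n+1-\gamma}$. Then every ground state of $\cL^\gamma u+u=|u|^{q-1}u$, that is, every minimizer in $S^\gamma\setminus\{0\}$ of}
\[
\big(\cE(v)+\|v\|_2^2\big)\big/\|v\|_{q+1}^2,
\]
\textit{is rotationally invariant up to a Heisenberg translation.}

\bigskip

The extremals of the corresponding Gagliardo--Nirenberg inequality are dilates of these minimizers, so they have the same symmetry.

For a measurable set $\Omega$, let $\lambda_1(\Omega)$ be the infimum of $\cE(v)/\|v\|_2^2$ over the nonzero $v\in S^\gamma$ which vanish almost everywhere outside $\Omega$. For $\gamma<\frac12$, the number $\cE(\mathbf 1_\Omega)$ is the fractional perimeter of $\Omega$, up to a constant factor (see \cite{FMPPS}).

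\bigskip

\textbf{Theorem C}. \textit{Let $n\geq3$, and prescribe a positive volume.}

\textit{(a) Let $0<\gamma\leq1$. Among all measurable sets of this volume, the minimum of $\lambda_1$ is attained by a rotationally invariant set.}

\textit{(b) Let $0<\gamma<\frac12$. Among all measurable sets of this volume, the minimum of the fractional perimeter is attained by a rotationally invariant set.}

\bigskip

The difficulty in these problems is that no isometry of $H_n$ is a reflection in a hypersurface. The moving plane arguments of Birindelli and Prajapat \cite{BP} and of Garofalo and Vassilev \cite{GV} therefore begin with a solution which is already symmetric in $z$. That assumption has been avoided for conformally invariant equations, whose solutions are explicit (see \cite{JL,FL,Li}). Chen, Kao and Lien \cite{CKL1,CKL2,CKL3} recently classified stable boundaries for $n\geq 2$ and solved Pansu's isoperimetric problem. There too the model is explicit. No explicit solution is known for the problems in Theorems B and C. For bounds on the Faber--Krahn constant, see Frank and Helffer \cite{FH}.

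We fix a vertical line and introduce a vector field $X$ which vanishes exactly where the bundle $\xi'$ of a level set is tangent to the spheres centered on that line. A bracket computation, similar to one in \cite{CCHY2} but without umbilicity, bounds the remaining angular derivative of $u$. This lets us build test functions on which $\cQ$ is negative unless $X\equiv0$. The line is chosen last, by a degree argument.

Several ingredients come from other sources. The balancing of test functions is due to Hersch \cite{H}, and Frank and Lieb \cite{FL} used it in $H_n$ with the Cayley transform. Testing with the length of a vector of Jacobi fields goes back to Sternberg and Zumbrun \cite{SZ}. Kalaj \cite{Ka} and Kitano \cite{Ki} proved symmetry in Riemannian settings by differentiating along spheres with a suitably chosen center. An identity of Codazzi type is also used in \cite{CKL1}.

We remark that our proof does not cover $n=1,2$ or solutions of higher index, and that Theorem C does not assert the symmetry of every optimal set. In Section 2 we prove an inequality on a single sphere. In Section 3 we construct the test functions. Theorem A is proved in Section 4, and Theorems B and C in Section 5. The bracket computation is given in Appendix A.

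\section{Complex tangencies and rotational symmetry}

From now on $n\geq3$ and $m:=2n-2\geq4$. Let $\Sp$ be the unit sphere of $\mathbb C^n$. For $p\in\Sp$ put $\cD_p=\{v\in\mathbb C^n:p^*v=0\}$, where $*$ is the conjugate transpose. Then $T_p\Sp=\cD_p\oplus\mathbb R\,ip$ and $\dim_{\mathbb R}\cD_p=m$. We write $\nabla'$ for the $\cD$-component of the gradient, and $D_v$ for the $\cD$-component of the Euclidean derivative $\partial_v$. Norms and traces of $DX$ are taken over $v\in\cD$.

Given $U\in C^\infty(\Sp)$, define a section $X$ of $\cD$ and functions $\sigma$, $s$ by
\begin{equation}\label{defX}
\grad U=2iX+\sigma\,ip,\qquad s=|X|.
\end{equation}
We will take $U(p)=u(rp,t)$. The bundle $\xi'$ of a level set of $u$ is the complex orthogonal complement of $\nabla u$. So at a regular point, $X=0$ means that $\xi'=\cD$.

\bigskip

\textbf{Lemma 2.1}. \textit{Let $2\cH$ be the Hessian of $U$ restricted to $\cD$. For $v\in\cD$ we have}
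\begin{gather}
\partial_vX=D_vX-(v^*X)p,\qquad D_vX=-i\cH v-\tfrac{\sigma}{2}v,\label{DX}\\
\langle\partial_{ip}X,iX\rangle=s^2-\tfrac12X(\sigma).\label{reeb}
\end{gather}
\textit{Moreover $\tr DX=\dv X=-\frac m2\sigma$, so that for Lipschitz functions $\phi$}
\begin{equation}\label{parts}
\int_\Sp X(\phi)=\frac m2\int_\Sp\phi\,\sigma .
\end{equation}

\begin{proof}
Differentiating $p^*X=0$ gives the first formula in \eqref{DX}. Differentiating \eqref{defX} gives $2\cH v=2iD_vX+i\sigma v$, which is the second. The Hessian of $U$ takes the value $-2\langle\partial_{ip}X,iX\rangle$ on $(ip,X)$ and the value $X(\sigma)-2s^2$ on $(X,ip)$. Its symmetry gives \eqref{reeb}. Finally $\tr(i\cH)=0$ and $\langle\partial_{ip}X,ip\rangle=0$.
\end{proof}

Thus $X\equiv0$ forces $\sigma\equiv0$. We need a quantitative form of this fact. A Lipschitz function has zero gradient almost everywhere on its zero set. Hence $DX$, $\sigma$ and $\nabla'\sigma$ vanish almost everywhere on $\{s=0\}$, and this set contributes nothing to the integrals below. On $\{s>0\}$ put
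\[
E=X/s,\qquad N=iE,\qquad x=\sigma/s,\qquad \omega=\langle dE,iE\rangle .
\]
By \eqref{DX}, for $v\in\cD$,
\begin{equation}\label{som}
v(s)=\langle\cH v,N\rangle-\tfrac\sigma2\langle v,E\rangle,\qquad
s\,\omega(v)=-\langle\cH v,E\rangle-\tfrac\sigma2\langle v,N\rangle .
\end{equation}
Therefore $E(s)+s\,\omega(N)=-\sigma$, and
\begin{equation}\label{Ex}
s^2E(x)=X(\sigma)+\sigma^2+\sigma s\,\omega(N).
\end{equation}

Let $\cF$ be the orthogonal complement of $E$ and $N$ in $\cD$, with projection $\Pi$. It is the complex tangent bundle of the level sets of $U$ in $\Sp$, and its real rank is $m-2>0$. Set
\[
\mathbf a=\Pi\cH E/s,\qquad \mathbf c=\Pi\cH N/s,\qquad M=\Pi\,DE|_{\cF},\qquad
\kappa=\sum_j\langle Me_j,ie_j\rangle ,
\]
where $\{e_j\}$ is an orthonormal basis of $\cF$. Let $M^+$ and $M^-$ be the complex linear and antilinear parts of $M$. From \eqref{DX} and \eqref{som} we get $\tr M=-\frac{m-2}{2}x$ and
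\begin{equation}\label{DE}
|DE|^2=|M^+|^2+|M^-|^2+2|\mathbf a|^2+|\mathbf c|^2+\omega(E)^2+\omega(N)^2 .
\end{equation}
The brackets of $\cF$ give the identity
\begin{equation}\label{cod}
\begin{split}
s^{-2}\dv(s^2i\mathbf a)={}&|M^+|^2-|M^-|^2-\kappa\,\omega(E)+|\mathbf a|^2+\langle i\mathbf a,\mathbf c\rangle\\
&+\tfrac{m-2}{2}\big(E(x)-x^2-2\big),
\end{split}
\end{equation}
which is proved in Appendix A. It resembles the equation $e_n\alpha=k^2-\alpha^2-kl$ which holds on umbilic hypersurfaces (Proposition 2.3 in \cite{CCHY2}).

\bigskip

\textbf{Proposition 2.2}. \textit{There holds}
\[
\int_\Sp s^2|DE|^2\geq\int_\Sp\Big[s^2\omega(N)^2+s^2E(x)+\Big(\frac m4-1\Big)\sigma^2-2s^2\Big].
\]

\begin{proof}
Let $\delta=\frac{2}{m-2}\leq1$, and add $\delta$ times \eqref{cod} to \eqref{DE}. The identity map and multiplication by $i$ are orthogonal complex linear maps of $\cF$, so
\[
(1+\delta)|M^+|^2\geq(1+\delta)\frac{(\tr M)^2+\kappa^2}{m-2}\geq\frac m4x^2+\frac\delta2\kappa^2 .
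\]
The three expressions
\[
(1-\delta)|M^-|^2,\qquad \tfrac\delta2\kappa^2-\delta\kappa\,\omega(E)+\omega(E)^2,\qquad
(2+\delta)|\mathbf a|^2+\delta\langle i\mathbf a,\mathbf c\rangle+|\mathbf c|^2
\]
are nonnegative. It follows that
\[
|DE|^2+\delta s^{-2}\dv(s^2i\mathbf a)\geq\omega(N)^2+E(x)+\Big(\frac m4-1\Big)x^2-2 .
\]
The field $s^2i\mathbf a=i\Pi\cH X$ is linear in $\cH$ and homogeneous of degree one in $X$. Extended by zero to $\{s=0\}$, it is therefore Lipschitz on $\Sp$. We multiply by $s^2$ and integrate.
\end{proof}

Now put $b=\frac29$ and define
\begin{equation}\label{defT}
\begin{split}
A&=\sqrt{s^2+b\sigma^2},\\
\cT&=(m+2)s^2-2X(\sigma)+|DX|^2+b|\nabla'\sigma|^2-|\nabla'A|^2 .
\end{split}
\end{equation}
For any vector field $R$ we have Lagrange's identity
\begin{equation}\label{lag}
(Rs)^2+b(R\sigma)^2-(RA)^2=b\,(sR\sigma-\sigma Rs)^2/A^2 .
\end{equation}

\bigskip

\textbf{Theorem 2.3}. \textit{For every $U\in C^\infty(\Sp)$,}
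\[
\int_\Sp\cT\geq\int_\Sp\Big[\Big(m-\frac{81}{32}\Big)s^2+\Big(\frac m2-\frac58\Big)\sigma^2\Big].
\]

\begin{proof}
Let $\nu=s^2E(x)/A$. Since $|DX|^2=|\nabla's|^2+s^2|DE|^2$, formula \eqref{lag} gives
\[
\cT\geq(m+2)s^2-2X(\sigma)+s^2|DE|^2+b\nu^2 .
\]
By \eqref{parts} and Proposition 2.2,
\[
\int_\Sp\cT\geq\int_\Sp\Big[ms^2-\Big(\frac{3m}4+1\Big)\sigma^2+s^2\omega(N)^2+A\nu+b\nu^2\Big].
\]
By \eqref{parts} and \eqref{Ex}, the function $(\frac m2+1)\sigma^2-A\nu+\sigma s\,\omega(N)$ has integral zero. After adding $\frac52$ times this function, the integrand becomes
\[
ms^2+\frac{m+3}{2}\sigma^2+\Big(s^2\omega(N)^2+\frac52\sigma s\,\omega(N)\Big)+\Big(b\nu^2-\frac32A\nu\Big).
\]
The first bracket is at least $-\frac{25}{16}\sigma^2$. The second is at least $-\frac{9}{16b}A^2=-\frac{81}{32}s^2-\frac9{16}\sigma^2$.
\end{proof}

\section{A family of test functions}

We will use the following standard facts (see \cite{F}).

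(i) $\cL$ commutes with Heisenberg translations and with the rotations $(z,t)\mapsto(Oz,t)$, $O\in U(n)$. A function in the domain of all powers of $\cL$ is smooth.

(ii) $S^\gamma\subset L^{q+1}$ for $1\leq q\leq\frac{n+1+\gamma}{n+1-\gamma}$, and $S^\gamma\subset L^2_{loc}$ compactly.

(iii) $e^{-\rho\cL^\gamma}$ is a Markov semigroup. Its kernel is positive and at most $C\rho^{-(n+1)/\gamma}$. In particular $\cE(|v|)\leq\cE(v)$.

Write $z=rp$ with $p\in\Sp$. For a function $u$ on $H_n$, let $\nabla_zu$ be its Euclidean gradient in $z$, and define the Hermitian matrix
\begin{equation}\label{defW}
W=\tfrac i2\big(z\,(\nabla_zu)^*-(\nabla_zu)\,z^*\big)=pX^*+Xp^*+\sigma pp^* .
\end{equation}
Here $X$ and $\sigma$ belong to $U(p)=u(rp,t)$, and we recover them as $\sigma=\tr W$ and $X=Wp-\sigma p$. For a Hermitian matrix $B$, $\tr(WB)$ is the derivative of $u$ along the rotations $e^{i\epsilon B}$. So $u$ is rotationally invariant if and only if $W=0$. We give matrices the Hilbert--Schmidt inner product, so that $|W|^2=2s^2+\sigma^2$.

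Let $w=r^2-2it$ and fix $a\in\mathbb C$ with $\operatorname{Re}a>0$. Put $g=\sqrt{6/5}$ and
\[
\zeta=\frac{a-w}{\bar a+w},\qquad \ell=|\zeta|^2\leq1,\qquad \tau=\frac{|\bar a+w|}{\bar a+w},\qquad
h=\frac{gm}{m+\ell},\qquad \beta=A+h\sigma .
\]
Our test function, with values in $\mathbb C^n\times\mathbb C$, is
\begin{equation}\label{psi}
\psi=(\psi_1,\psi_2)=\big(\tau(gX+\beta p),\ A\zeta\big).
\end{equation}
We pair it with the matrix
\[
\chi=\frac{g^2+1+\ell}{2}\,(W-\sigma I)+\Big[\big((1+\ell)b+h^2\big)\sigma+2hA\Big]I .
\]
Since $\langle W,W-\sigma I\rangle=2s^2$ and $\langle W,I\rangle=\sigma$, we have
\begin{equation}\label{pair}
\langle W,\chi\rangle=g^2s^2+\beta^2+\ell A^2=|\psi|^2 .
\end{equation}
No equation for $u$ is needed in the next result.

\bigskip

\textbf{Theorem 3.1}. \textit{Suppose $u$ is smooth and $W\in S^1$. Then $\psi$ and $\chi$ lie in $S^1$, $\|\nabla\psi\|_2+\|\nabla\chi\|_2\leq C\|\nabla W\|_2$, and}
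\[
\int\big(\langle\nabla W,\nabla\chi\rangle-|\nabla\psi|^2\big)\geq\frac1{24}\int\frac{s^2+\sigma^2}{r^2}.
\]

\begin{proof}
Put $R_0=r\nabla_p$ and $R_1=r\nabla_{ip}$. For any function $\phi$,
\[
r^2|\nabla\phi|^2=|\nabla'\phi|^2+|R_0\phi|^2+|R_1\phi|^2,
\]
where $\nabla'$ acts on the variable $p\in\Sp$. We have $R_0p=0$, $R_1p=ip$, $R_0w=2r^2$ and $R_1w=2ir^2$. Hence $R_1\zeta=iR_0\zeta$ and $|R_0\zeta|=1-\ell$. Also $R_j(\tau p)=i\eta_j\tau p$ with real $\eta_j$, where
\[
\eta_1+i\eta_0=1-\frac{2r^2}{\bar a+w}=\frac{\bar a-\bar w}{\bar a+w}.
\]
With sums over $j=0,1$, and since $|dh/d\ell|\leq g/4$, we get
\begin{equation}\label{coef}
\sum\eta_j^2=\ell,\qquad \sum|R_j\zeta|^2=2(1-\ell)^2,\qquad
\sum(R_jh)^2\leq\tfrac3{10}\ell(1-\ell)^2\leq2b\,\ell(1-\ell).
\end{equation}
It follows that $|\nabla\psi|+|\nabla\chi|\leq C(|\nabla W|+|W|/r)$. As $W=O(r)$ near the $t$-axis, $\psi$ and $\chi$ are locally Lipschitz. Hardy's inequality in the variable $r$ gives $\|W/r\|_2\leq\|\nabla W\|_2/(n-1)$. This proves the first assertions.

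Write $r^2(\langle\nabla W,\nabla\chi\rangle-|\nabla\psi|^2)=G'+G_0+G_1$, according to the directions $\cD$, $R_0$, $R_1$. Almost everywhere on $\{s=0\}$ we have $W=0$, so all terms vanish there. We work on $\{s>0\}$.

\textbf{Step 1}. The directions in $\cD$. Here $\zeta$, $\tau$ and $h$ are constant. By \eqref{DX}, for $v\in\cD$,
\begin{align*}
\partial_vW&=vX^*+Xv^*+p(D_vX+\sigma v)^*+(D_vX+\sigma v)p^*+\big(v(\sigma)-2\langle X,v\rangle\big)pp^*,\\
\tau^{-1}\partial_v\psi_1&=gD_vX+\beta v+\big(v(\beta)-g\,v^*X\big)p .
\end{align*}
We sum the squares over an orthonormal basis of $\cD$. Using $\tr DX=-\frac m2\sigma$, we obtain
\begin{align*}
\tfrac12\big(|\nabla'W|^2-|\nabla'\sigma|^2\big)&=(m+2)s^2-2X(\sigma)+|DX|^2,\\
|\nabla'\psi_1|^2&=g^2|DX|^2-gm\beta\sigma+m\beta^2+|\nabla'\beta|^2-2gX(\beta)+2g^2s^2 .
\end{align*}
Since $|\nabla'\psi_2|^2=\ell|\nabla'A|^2$, it follows that
\[
G'=(1+\ell)\cT+g^2\big(ms^2-2X(\sigma)\big)-m\beta^2+gm\beta\sigma+2gX(\beta).
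\]
By \eqref{parts}, for fixed $r$ and $t$,
\begin{equation}\label{G'}
\int_\Sp G'=\int_\Sp\big[(1+\ell)\cT+g^2ms^2-m(\beta-g\sigma)^2\big].
\end{equation}

\textbf{Step 2}. The directions $R_0$ and $R_1$. The vectors $X_0=R_0X$ and $X_1=R_1X-iX$ lie in $\cD$, and
\begin{align*}
R_jW&=pX_j^*+X_jp^*+(R_j\sigma)pp^*,\\
\tau^{-1}R_j\psi_1&=g(X_j+i\eta_jX)+(R_j\beta+i\eta_j\beta)p .
\end{align*}
Both $\langle R_jW,R_j\chi\rangle$ and $|R_j\psi_2|^2$ contain the term $A(R_jA)(R_j\ell)$, which cancels. What remains is
\begin{align*}
G_j={}&(1+\ell)\big(|X_j|^2+b(R_j\sigma)^2-(R_jA)^2\big)-2g^2\eta_j\langle X_j,iX\rangle-\eta_j^2(g^2s^2+\beta^2)\\
&+2(R_jh)(AR_j\sigma-\sigma R_jA)-\sigma^2(R_jh)^2-A^2|R_j\zeta|^2 .
\end{align*}
Put $\omega_j=\langle X_j,iX\rangle/s^2$ and $\nu_j=(sR_j\sigma-\sigma R_js)/A$. By \eqref{lag}, the first bracket is at least $s^2\omega_j^2+b\nu_j^2$. Moreover $AR_j\sigma-\sigma R_jA=s\nu_j$. Completing the squares in $\omega_j$ and $\nu_j$, we get
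\[
G_j\geq-\eta_j^2\big((g^2+g^4)s^2+\beta^2\big)-A^2\big(|R_j\zeta|^2+(R_jh)^2/b\big).
\]
By \eqref{coef},
\begin{equation}\label{Gj}
G_0+G_1\geq-\ell(g^2+g^4)s^2-\ell\beta^2-2(1-\ell)A^2 .
\end{equation}

\textbf{Step 3}. The function $h$ was chosen so that
\[
m(\beta-g\sigma)^2+\ell\beta^2=(m+\ell)A^2+\frac{g^2m\ell}{m+\ell}\sigma^2\leq(m+\ell)A^2+g^2\ell\sigma^2 .
\]
We combine this with \eqref{G'}, \eqref{Gj} and Theorem 2.3. The result is
\[
\int_\Sp(G'+G_0+G_1)\geq\int_\Sp(c_1s^2+c_2\sigma^2),
\]
where
\begin{align*}
c_1&=(1+\ell)\big(m-\tfrac{81}{32}\big)+g^2m-\ell(g^2+g^4)-(m+2-\ell)\\
&=\big(\tfrac{6m}{5}-\tfrac{145}{32}\big)+\ell\big(m-\tfrac{49}{32}-\tfrac{66}{25}\big),\\
c_2&=(1+\ell)\big(\tfrac m2-\tfrac58\big)-b(m+2-\ell)-g^2\ell\\
&=\tfrac{20m-77}{72}+\ell\big(\tfrac m2-\tfrac58+\tfrac29-\tfrac65\big).
\end{align*}
Both increase with $m$. For $m=4$ and $0\leq\ell\leq1$ we have $c_1=\frac{43}{160}-\frac{137}{800}\ell\geq\frac{39}{400}$ and $c_2=\frac1{24}+\frac{143}{360}\ell\geq\frac1{24}$. It remains to divide by $r^2$ and integrate in $r$ and $t$.
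\end{proof}

For $0<\gamma<1$ we use the extension of Caffarelli and Silvestre \cite{CS}, in its spectral form \cite{ST}. There are a constant $c_\gamma>0$ and a continuous function $\Phi$ on $[0,\infty)$, with $\Phi(0)=1$ and exponential decay, such that the following holds. Put
\[
\tilde\cE(\Psi)=c_\gamma\int_0^\infty y^{1-2\gamma}\big(\|\nabla\Psi\|_2^2+\|\partial_y\Psi\|_2^2\big)\,dy,\qquad
\tilde v(y)=\Phi(y\cL^{1/2})v .
\]
If $v\in S^\gamma$, then $\tilde\cE(\tilde v)=\cE(v)$. If $\Psi\in C([0,\infty);L^2)$ and $\tilde\cE(\Psi)<\infty$, then $\Psi(0)\in S^\gamma$ and
\begin{equation}\label{ext}
\cE(\Psi(0))\leq\tilde\cE(\Psi),\qquad \tilde\cE(\tilde v,\Psi)=\cE(v,\Psi(0)).
\end{equation}

\bigskip

\textbf{Corollary 3.2}. \textit{Let $0<\gamma\leq1$ and $u\in L^2$. Suppose the distribution $W$ lies in $S^\gamma$ and is not zero. Then $\psi,\chi\in S^\gamma$ and $\cE(\psi)<\cE(W,\chi)$.}

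\begin{proof}
Observe that $\psi$ and $\chi$ are pointwise Lipschitz functions of $W$. By (i), forming $W$ commutes with bounded functions of $\cL$.

Let $\gamma=1$. Apply Theorem 3.1 to $e^{-\epsilon\cL}u$ and let $\epsilon\to0$. Then $W_\epsilon\to W$ strongly in $S^1$. The functions $\psi_\epsilon$ and $\chi_\epsilon$ converge in $L^2$ and are bounded in $S^1$, so they converge weakly in $S^1$. By lower semicontinuity, the inequality of Theorem 3.1 holds in the limit.

Let $\gamma<1$. For $y>0$ the function $\tilde u(y)$ is smooth, and its matrix is $\tilde W(y)$. Let $\Psi(y)$ and $Y(y)$ be the corresponding $\psi$ and $\chi$. They have finite energy $\tilde\cE$. With a dot for $\partial_y$,
\[
\langle\dot{\tilde W},\dot Y\rangle-|\dot\Psi|^2=(1+\ell)\big(|\dot X|^2+b\dot\sigma^2-\dot A^2\big)\geq0 .
\]
Together with Theorem 3.1 for each $y$, this gives $\tilde\cE(\Psi)<\tilde\cE(\tilde W,Y)$. We conclude by \eqref{ext}.
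\end{proof}

\section{Proof of Theorem A}

We first show that the derivatives of $u$ along symmetries can be used in $\cQ$. We then choose the parameter $a$ and the axis.

\bigskip

\textbf{Lemma 4.1}. \textit{Let $f$ be as in Theorem A and let $u$ solve \eqref{eq}. Then the form $\int(f'(u)-f'(0))v^2$ is compact on $S^\gamma$. If $K$ generates a one-parameter group of Heisenberg translations or of rotations, then $Ku\in S^\gamma$ and $\cQ(Ku,\cdot)=0$.}

\begin{proof}
Let $V=f'(u)$. The function $V-f'(0)$ is bounded, and $\{|V-f'(0)|>\delta\}$ has finite measure for every $\delta>0$. So the compactness follows from (ii).

Let $u_\epsilon$ be the composition of $u$ with the flow of $K$, and let $v_\epsilon=u_\epsilon-u$. Then
\[
\cL^\gamma v_\epsilon=V_\epsilon v_\epsilon,\qquad V_\epsilon=\int_0^1f'(u+\rho v_\epsilon)\,d\rho .
\]
The $V_\epsilon$ are uniformly bounded and converge to $V$ in measure. By (ii), they converge to $V$ in norm as forms on $S^\gamma$. Also $v_\epsilon/\epsilon\to Ku$ as distributions.

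Suppose $\|v_\epsilon\|_{S^\gamma}/|\epsilon|\to\infty$ along a sequence. Then $\hat v_\epsilon=v_\epsilon/\|v_\epsilon\|_{S^\gamma}$ tends weakly to zero, and so
\[
\cE(\hat v_\epsilon)+|f'(0)|\,\|\hat v_\epsilon\|_2^2=\int\big(V_\epsilon-f'(0)\big)\hat v_\epsilon^2\to0 .
\]
This contradicts the normalization. Hence $v_\epsilon/\epsilon$ is bounded in $S^\gamma$ and converges weakly to $Ku$. We pass to the limit in its equation.
\end{proof}

\textbf{Lemma 4.2}. \textit{Let $\mu$ be a probability measure on $\{\operatorname{Re}w>0\}$. There is exactly one $a$ in this half plane such that}
\[
\int\frac{a-w}{\bar a+w}\,d\mu(w)=0 .
\]
\textit{It depends continuously on $\mu$ under weak convergence of probability measures.}

\begin{proof}
This is the usual conformal center of mass. Let $d$ be the hyperbolic distance and $F(d)=2\log\cosh\frac d2$. Then $F'(d(a,w))=\tanh\frac{d(a,w)}2=|\zeta|$. The function
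\[
a\mapsto\int\big[F(d(a,w))-F(d(1,w))\big]\,d\mu(w)
\]
is strictly convex along geodesics, and its critical points are exactly the required points $a$. If a fixed compact set has measure at least $\frac23$, this function is bounded below by $\frac13d(1,a)-C$. So it has a unique critical point, which stays in a compact set when $\mu$ runs through a convergent sequence. Continuity then follows from uniqueness.
\end{proof}

\begin{proof}
\textbf{(of Theorem A)} We may assume $u\neq0$. For $z_0\in\mathbb C^n$ we perform the construction of Section 3 about the vertical line through $(z_0,0)$. That is, we apply it to $u$ composed with the translation by $(z_0,0)$, and translate the result back. In the original coordinates,
\[
p=\frac{z-z_0}{|z-z_0|},\qquad w=|z-z_0|^2-2i\big(t+\langle iz_0,z\rangle\big),
\]
and \eqref{defW} becomes
\begin{equation}\label{Wz}
W_{z_0}=W_0+\tfrac i2\big(Pz_0^*-z_0P^*\big)+u_t\,z_0z_0^*,\qquad P=\nabla_zu+iz\,u_t .
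\end{equation}
The function $u_t$ and the components of $P$ are derivatives of $u$ along Heisenberg translations. By Lemma 4.1, they and the entries of $W_{z_0}$ lie in $S^\gamma$ and in the kernel of $\cQ$.

Suppose the theorem fails, so that $W_{z_0}\neq0$ for every $z_0$. By Corollary 3.2 and \eqref{pair}, for every $z_0$ and every $a$,
\begin{equation}\label{neg}
\cQ(\psi)<\cE(W_{z_0},\chi)-\int f'(u)\langle W_{z_0},\chi\rangle=0 .
\end{equation}
Here $\cQ(\psi)$ is the sum over the $2n+2$ real components of $\psi$.

In particular $\cQ$ takes negative values. By Lemma 4.1 it is weakly lower semicontinuous, so its minimum $\lambda<0$ on the unit sphere of $L^2$ is attained by some $\varphi$. By (iii) we may take $\varphi\geq0$. For large $C$ we have
\[
\varphi=(\cL^\gamma+C)^{-1}\big(f'(u)+\lambda+C\big)\varphi ,
\]
and so $\varphi>0$ almost everywhere. Since the index is at most one, $\cQ\geq0$ on the $L^2$-orthogonal complement of $\varphi$. Since $u_t$ is in the kernel of $\cQ$, we have $\int u_t\varphi=0$. To contradict \eqref{neg}, it suffices to find $z_0$ and $a$ with $\int\psi\varphi=0$.

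Push the nonzero finite measure $A\varphi\,dz\,dt$ forward by $w$, and normalize it. This gives a probability measure $\mu_{z_0}$ on the half plane. By \eqref{Wz} and dominated convergence, it depends continuously on $z_0$. Lemma 4.2 gives a continuous function $a(z_0)$ for which $\int\psi_2\varphi=0$. With this choice of $a$,
\[
\Xi(z_0)=\int\psi_1\varphi
\]
is a continuous map from $\mathbb C^n$ to $\mathbb C^n$.

Let $|z_0|\to\infty$ with $z_0/|z_0|\to e$. Then $p\to-e$ and $w/|z_0|^2\to1$ pointwise, while $W_{z_0}/|z_0|^2\to u_t\,ee^*$ in $L^2$. Hence, in $L^2$,
\[
\frac{\sigma}{|z_0|^2}\to u_t,\qquad \frac{X}{|z_0|^2}\to0,\qquad \frac{A}{|z_0|^2}\to\sqrt b\,|u_t| .
\]
Note that $u_t\neq0$, because $0\neq u\in L^2$. So the images of $\mu_{z_0}$ under $w\mapsto w/|z_0|^2$ converge to the unit mass at $1$. By Lemma 4.2, $a(z_0)/|z_0|^2\to1$. It follows that $\zeta\to0$, $\tau\to1$ and $h\to g$ pointwise, and
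\[
\frac{\Xi(z_0)}{|z_0|^2}\to-e\int\big(\sqrt b\,|u_t|+gu_t\big)\varphi=-e\sqrt b\int|u_t|\varphi .
\]
Therefore $\langle\Xi(z_0),z_0\rangle<0$ on a large sphere. By Brouwer's theorem, $\Xi$ has a zero. There $\int\psi\varphi=0$, which is the desired contradiction.
\end{proof}

\section{Proof of Theorem B and Theorem C}

By (iii), $(\cL^\gamma+1)^{-1}$ maps $L^{\rho}$ to $L^{\rho'}$ whenever $0\leq\frac1\rho-\frac1{\rho'}<\frac{\gamma}{n+1}$. Suppose $u\in S^\gamma$ solves $\cL^\gamma u=f(u)$ with $|f(u)|\leq C(|u|+|u|^q)$, and $q$ is as in Theorem B. Then $\frac{q-1}{q+1}<\frac\gamma{n+1}$. Starting from $u\in L^2\cap L^{q+1}$, finitely many applications of this mapping property show that $u$ is bounded.

\begin{proof}
\textbf{(of Theorem B)} A positive multiple $u$ of a minimizer solves $\cL^\gamma u=|u|^{q-1}u-u$, so it is bounded. By minimality, $\cQ(v)\geq0$ whenever $\int|u|^{q-1}uv=0$. Thus the index is at most one, and Theorem A applies.
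\end{proof}

For Theorem C we approximate by problems to which Theorem A applies, and use concentration-compactness \cite{Lions}. Let $F_1\leq F_2\leq\cdots$ be nonnegative functions in $C^2(\mathbb R)$ such that $F_k(0)=0$ and each $F_k''$ is bounded. Let $F_\infty=\sup F_k$. For $1\leq k\leq\infty$ put
\[
J_k(v)=\cE(v)+\int F_k(v),\qquad \Lambda_k=\inf\{J_k(v):\|v\|_2=1\}.
\]

\bigskip

\textbf{Proposition 5.1}. \textit{Suppose $\Lambda:=\Lambda_\infty<\infty$, and $F_1(\rho)\geq(\Lambda+2)\rho^2$ for $|\rho|\leq\delta$, with some $\delta>0$. Then $\Lambda$ is attained by a rotationally invariant function.}

\begin{proof}
\textbf{Step 1}. Let $\vartheta=1-\frac\gamma{n+1}\in(0,1)$. If $\|v\|_2^2=\theta>0$, a Heisenberg dilate of $v$ has norm one. This gives
\begin{equation}\label{dil}
\Lambda_k\leq\theta^{-\vartheta}\cE(v)+\theta^{-1}\int F_k(v).
\end{equation}
Hence $J_k(v)>\theta\Lambda_k$ if $0<\theta<1$, for all $k\leq\infty$.

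\textbf{Step 2}. Let $\|v\|_2=1$ and $J_1(v)\leq\Lambda+1$. Then $\int_{|v|>\delta}v^2\geq\frac1{\Lambda+2}$. Put $v'=e^{-\epsilon\cL}v$, so that $\|v-v'\|_2^2\leq\epsilon^\gamma(\Lambda+1)$. If $|v'|\leq\frac\delta2$ everywhere, then $|v|\leq2|v-v'|$ on $\{|v|>\delta\}$. This is impossible for a fixed small $\epsilon$. So after a translation, $|v'(0)|\geq\frac\delta2$.

Now $v\mapsto v'(0)$ is a bounded functional on $L^2$. Therefore any sequence $v_j$ of such functions, after translations, has a subsequence which converges weakly in $S^\gamma$ and almost everywhere to some $v\neq0$. Let $\theta=\|v\|_2^2$. For $k<\infty$, the Brezis--Lieb lemma \cite{BL} and Step 1 give
\begin{equation}\label{split}
J_k(v_j)=J_k(v)+J_k(v_j-v)+o(1)\geq J_k(v)+(1-\theta)\Lambda_k+o(1).
\end{equation}

\textbf{Step 3}. Fix $k<\infty$ and apply \eqref{split} to a minimizing sequence. We get $J_k(v)\leq\theta\Lambda_k$, so $\theta=1$ by Step 1. Thus $\Lambda_k$ is attained by some $u_k$. It solves $\cL^\gamma u_k=f(u_k)$, where
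\[
f(\rho)=\lambda\rho-\tfrac12F_k'(\rho),\qquad \lambda=\cE(u_k)+\tfrac12\int u_kF_k'(u_k).
\]
For $v=cu_k$, the right side of \eqref{dil} is smallest at $c=1$. Differentiating in $c$ gives
\[
\lambda=\vartheta\,\cE(u_k)+\int F_k(u_k)\leq\Lambda .
\]
Hence $f'(0)\leq\Lambda-(\Lambda+2)<0$. The function $u_k$ is bounded, and $\cQ\geq0$ on its orthogonal complement. By Theorem A, $u_k$ is invariant under the rotations about some vertical line.

\textbf{Step 4}. Apply Step 2 to the sequence $u_j$, and let $\Lambda_*=\lim\Lambda_j\leq\Lambda$. Since $J_k(u_j)\leq\Lambda_j$ for $j\geq k$, formula \eqref{split} gives $\Lambda_*\geq J_k(v)+(1-\theta)\Lambda_k$. Letting $k\to\infty$, we obtain $J_\infty(v)\leq\theta\Lambda_*\leq\theta\Lambda$. By Step 1, $\theta=1$. So $v$ attains $\Lambda$, and $u_j\to v$ in $L^2$.

For large $j$, a fixed compact set carries more than half of $\int u_j^2$. If the axes of the $u_j$ went to infinity, the rotation by $\pi$ about the axis would move this set off itself, which is impossible. So the axes subconverge to a vertical line, and $v$ is invariant under the rotations about that line. A Heisenberg translation moves it to the $t$-axis.
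\end{proof}

\begin{proof}
\textbf{(of Theorem C)} To prove (a), take $F_k(\rho)=\rho^2/(\rho^2+\epsilon_k^2)$, with $\epsilon_k\downarrow0$ and $\epsilon_1$ small. Then $J_\infty(v)=\cE(v)+|\{v\neq0\}|$, and $\Lambda$ is the infimum of $\lambda_1(\Omega)+|\Omega|$ over all measurable sets. Let $v$ be given by Proposition 5.1. The rotationally invariant set $\{v\neq0\}$ attains this infimum. So it minimizes $\lambda_1$ among sets of its own volume, and its dilates do so for every other volume.

To prove (b), take $F_k(\rho)=C_k\rho^2(1-\rho)^2/(1+\rho^2)$, with $C_k\uparrow\infty$ and $C_1$ large. Then $J_\infty$ equals $\cE$ on indicator functions and is infinite elsewhere. A smooth bounded set has finite fractional perimeter when $\gamma<\frac12$, so $\Lambda<\infty$. Proposition 5.1 gives a rotationally invariant minimizer of volume one, and we dilate it.
\end{proof}

\section{Appendix A: proof of the identity (\ref{cod})}

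We compute at a point where $s>0$. Choose a local orthonormal frame $e_1,\dots,e_{m-2}$ of $\cF$ with $e_{n-2+j}=ie_j$ for $j\leq n-2$, such that $\Pi\,de_j=0$ at the point. All sums run over $1\leq j\leq m-2$. By \eqref{som}, $i\mathbf a=\sum\omega(ie_j)e_j$. Up to signs, multiplication by $i$ permutes the frame. Hence
\begin{equation}\label{A1}
\dv(i\mathbf a)=\frac12\sum d\omega(e_j,ie_j)+\frac12\sum\omega([e_j,ie_j])+\sum\omega(ie_j)\dv e_j .
\end{equation}

For the first sum, note that $d\omega(v,v')=2\langle\partial_{v'}E,i\partial_vE\rangle$, and that $\partial_vE=Mv+\omega(v)N$ for $v\in\cF$. So
\begin{equation}\label{A2}
\frac12\sum d\omega(e_j,ie_j)=\sum\langle M(ie_j),iMe_j\rangle=|M^+|^2-|M^-|^2 .
\end{equation}

For the second sum, the brackets have no $\cF$-component at the point. If $Y$ is a field orthogonal to $\cF$, then
\[
\frac12\sum\langle[e_j,ie_j],Y\rangle=-\sum\langle\partial_{e_j}Y,ie_j\rangle .
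\]
Taking $Y=ip$, $E$ and $N$, we find
\[
\frac12\sum[e_j,ie_j]=-(m-2)\,ip-\kappa E+\frac{m-2}2\,xN .
\]
This is the analogue of the formula for $[e_\beta,e_{n+\beta}]$ in Section 2 of \cite{CCHY2}. By \eqref{reeb}, $\omega(ip)=1-X(\sigma)/(2s^2)$. Using \eqref{Ex}, we get
\begin{equation}\label{A3}
\frac12\sum\omega([e_j,ie_j])=-\kappa\,\omega(E)+\frac{m-2}{2}\big(E(x)-x^2-2\big).
\end{equation}

For the third sum, $\dv e_j=-\langle e_j,\partial_EE+\partial_NN\rangle$ at the point. By \eqref{DX}, $\Pi\partial_EE=-i\mathbf a$ and $\Pi\partial_NN=\mathbf c$. So
\begin{equation}\label{A4}
\sum\omega(ie_j)\dv e_j=|\mathbf a|^2-\langle i\mathbf a,\mathbf c\rangle .
\end{equation}
Finally, by \eqref{som}, the derivative of $s^2$ along $i\mathbf a$ is $2s^2\langle i\mathbf a,\mathbf c\rangle$. Together with \eqref{A1}--\eqref{A4}, this gives \eqref{cod}.

\begin{thebibliography}{99}

\bibitem{BP} I. Birindelli and J. Prajapat, Nonlinear Liouville theorems in the Heisenberg group via the moving plane method, Comm. Partial Differential Equations 24 (1999), 1875--1890.

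\bibitem{BL} H. Brezis and E. Lieb, A relation between pointwise convergence of functions and convergence of functionals, Proc. Amer. Math. Soc. 88 (1983), 486--490.

\bibitem{CS} L. Caffarelli and L. Silvestre, An extension problem related to the fractional Laplacian, Comm. Partial Differential Equations 32 (2007), 1245--1260.

\bibitem{CKL1} W.-C. Chen, W.-T. Kao and C.-K. Lien, Stable rigidity in the Heisenberg groups, arXiv:2610.03900.

\bibitem{CKL2} W.-C. Chen, W.-T. Kao and C.-K. Lien, The isoperimetric inequality in higher-dimensional Heisenberg groups, arXiv:2610.03905.

\bibitem{CKL3} W.-C. Chen, W.-T. Kao and C.-K. Lien, The sharp isoperimetric inequality in the first Heisenberg group, arXiv:2610.07632.

\bibitem{CCHY1} J.-H. Cheng, H.-L. Chiu, J.-F. Hwang and P. Yang, Umbilicity and characterization of Pansu spheres in the Heisenberg group, J. Reine Angew. Math. 738 (2018), 203--235.

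\bibitem{CCHY2} J.-H. Cheng, H.-L. Chiu, J.-F. Hwang and P. Yang, Umbilic hypersurfaces of constant sigma-k curvature in the Heisenberg group, Calc. Var. Partial Differential Equations 55 (2016); arXiv:1512.05859.

\bibitem{FMPPS} F. Ferrari, M. Miranda Jr., D. Pallara, A. Pinamonti and Y. Sire, Fractional Laplacians, perimeters and heat semigroups in Carnot groups, Discrete Contin. Dyn. Syst. Ser. S 11 (2018), 477--491.

\bibitem{F} G. B. Folland, Subelliptic estimates and function spaces on nilpotent Lie groups, Ark. Mat. 13 (1975), 161--207.

\bibitem{FH} R. L. Frank and B. Helffer, On Courant and Pleijel theorems for sub-Riemannian Laplacians, J. \'Ec. polytech. Math. 12 (2025), 1083--1160.

\bibitem{FL} R. L. Frank and E. H. Lieb, Sharp constants in several inequalities on the Heisenberg group, Ann. of Math. 176 (2012), 349--381.

\bibitem{GV} N. Garofalo and D. Vassilev, Symmetry properties of positive entire solutions of Yamabe-type equations on groups of Heisenberg type, Duke Math. J. 106 (2001), 411--448.

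\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, Symmetry of positive solutions of nonlinear elliptic equations in $\mathbb R^n$, Adv. in Math. Suppl. Stud. 7A (1981), 369--402.

\bibitem{H} J. Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, C. R. Acad. Sci. Paris 270 (1970), 1645--1648.

\bibitem{JL} D. Jerison and J. M. Lee, Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem, J. Amer. Math. Soc. 1 (1988), 1--13.

\bibitem{Ka} D. Kalaj, The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type, arXiv:2607.20055.

\bibitem{Ki} S. Kitano, Stable extremal domains on spheres, arXiv:2612.16056.

\bibitem{Li} J. Li, Classification of positive entire solutions of the CR Yamabe equation on the Heisenberg group, arXiv:2608.10642.

\bibitem{Lions} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, part 1, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984), 109--145.

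\bibitem{SZ} P. Sternberg and K. Zumbrun, A Poincar\'e inequality with applications to volume-constrained area-minimizing surfaces, J. Reine Angew. Math. 503 (1998), 63--85.

\bibitem{ST} P. R. Stinga and J. L. Torrea, Extension problem and Harnack's inequality for some fractional operators, Comm. Partial Differential Equations 35 (2010), 2092--2122.

\end{thebibliography}

\end{document}
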